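\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sX}{\mathsf{X}}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Trop}{Trop}

\title{\textsf{The class of a matroid in the Grassmannian}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The class of a torus orbit closure in the Grassmannian is given by a formula that makes sense for every matroid. We prove Speyer's conjecture that the Schubert coefficients of this class are nonnegative for every matroid, realizable or not. We also prove the stronger statement in equivariant cohomology. More generally, every product of Schur classes of matroids is nonnegative and satisfies the Hodge index theorem. The proof writes each coefficient as the Hodge--Riemann square of a product of Vandermonde determinants.
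\end{abstract}

\section{\textsf{Introduction.}}

Ardila and Boocher \cite{AB} studied the closure of a linear space $L\subset\CC^n$ in $(\PP^1)^n$. Its multidegree lists the bases of a matroid, and its bidegree is the $h$-polynomial of that matroid. Both answers make sense for matroids that do not come from linear spaces, and both stay nonnegative, because they count something. Ardila and Boocher asked what happens in products of larger projective spaces.

A very symmetric version of their question leads to a much harder positivity problem. Let $r=\dim L$. Regard $L^{\oplus r}$ as the space of $r\times n$ matrices with rows in $L$, and send a matrix to the list of its columns in $(\PP^{r-1})^n$. The closure of the image is stable under $\mathrm{GL}_r$. Its multidegree for the grading by rows, which takes the place of the bidegree, is therefore a nonnegative combination of Schur polynomials. The coefficients are those of the class of the torus orbit closure of $L$ in the Grassmannian \cite{BF17}.

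These coefficients depend only on the matroid of $L$ \cite{Speyer}, and the formula for them makes sense for every matroid. But the formula is a sum of rational functions with a great deal of cancellation, and the geometric reason for its positivity requires a linear space. Speyer conjectured that positivity holds nevertheless. Berget and Fink recorded this conjecture and proposed equivariant strengthenings \cite[Section 9]{BF22}. Our main result is the following.

\begin{theorem}\label{thm:short}
The class of any matroid in the cohomology of the Grassmannian is a nonnegative combination of Schubert classes. In torus-equivariant cohomology, its Schubert coefficients are polynomials in the simple roots with nonnegative coefficients.
\end{theorem}

We define the class of a matroid in Section \ref{sec:class}, state our results precisely in Sections \ref{sec:results} and \ref{sec:schurresults}, and discuss earlier work in Section \ref{sec:related}. Sections \ref{sec:matroids} and \ref{sec:hodge} contain the published results that we use. Section \ref{sec:nef} proves a Hodge--Riemann inequality on the boundary of the ample cone. Section \ref{sec:tower} builds the fan to which we apply it, and Section \ref{sec:proofs} completes the proofs.

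\subsection{\textsf{The class of a matroid.}}\label{sec:class}

Let $N=\{w\in\RR^n : w_1=0\}$. The \emph{simple roots} $\alpha_k=w_{k+1}-w_k$, for $1\le k<n$, are coordinates on $N$. Each permutation $\sigma$ of $[n]$ determines a \emph{chamber} $w_{\sigma(1)}\ge\cdots\ge w_{\sigma(n)}$. Let $\cP$ be the graded ring of continuous functions $f:N\to\RR$ that agree with a polynomial $f_\sigma$ on each chamber. This is the equivariant cohomology ring of the permutohedral variety $X_n$, and equivariant integration is the $\RR[\alpha]$-linear map
\[
\int:\cP\longrightarrow\RR[\alpha_1,\dots,\alpha_{n-1}],\qquad
\int f=\sum_{\sigma}\frac{f_\sigma}{(w_{\sigma(1)}-w_{\sigma(2)})\cdots(w_{\sigma(n-1)}-w_{\sigma(n)})}.
\]
It lowers degrees by $n-1$ and preserves integrality \cite{Brion}.

Let $M$ be a matroid of rank $r$ on $[n]$. For $w\in N$, let $g_1(w)\ge\cdots\ge g_r(w)$ be the weights of the elements of a basis of $M$ of maximum $w$-weight. The functions $g_i$ lie in $\cP$. Up to sign conventions, they are the Chern roots of the dual tautological class $\mathcal{S}_M^\vee$ of Berget, Eur, Spink and Tseng \cite{BEST}.

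Let $\lambda=(\lambda_1\ge\cdots\ge\lambda_r\ge0)$ be a partition with $\lambda_1\le n-r$; every partition attached to a matroid will be of this form. Put $m_j=\lambda_j+r-j$. The \emph{factorial Schur polynomial} of $\lambda$ is
\[
s_\lambda(x_1,\dots,x_r\,|\,w)=\frac{\det\big[(x_i-w_1)(x_i-w_2)\cdots(x_i-w_{m_j})\big]_{1\le i,j\le r}}{\prod_{i<j}(x_i-x_j)},
\]
and the \emph{Schur class} of $M$ is
\[
s_\lambda(M)=s_\lambda(g_1,\dots,g_r\,|\,w)\in\cP .
\]

\begin{definition}\label{def:c}
Let $1=e_1<\cdots<e_c$ be the least elements of the connected components of $M$. The \emph{equivariant Schubert coefficients} of $M$ are
\[
c_\lambda(M)=\int s_\lambda(M)\prod_{i=2}^{c}\max(0,w_{e_i})\ \in\ \ZZ[\alpha_1,\dots,\alpha_{n-1}].
\]
When $|\lambda|=n-c$ this is an integer $d_\lambda(M)$, the \emph{Schubert coefficient} of $M$.
\end{definition}

The product is empty for a connected matroid. In general its effect is to replace $X_n$ by the product of the permutohedral varieties of the components.

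Suppose that $M$ is the matroid of a linear space $L$.\footnote{Our $M$ has rank $\dim L$. It is dual to the matroid used in \cite{AB}.} Factorial Schur polynomials are the equivariant classes of Schubert varieties \cite{KT}. Hence $c_\lambda(M)$ is the coefficient, in the class of the torus orbit closure of $L$, of the opposite Schubert variety of dimension $|\lambda|$ indexed by $\lambda$. In this case $d_\lambda(M)\ge0$ by Kleiman's transversality theorem, and $c_\lambda(M)$ has nonnegative coefficients by a theorem of Graham \cite{Graham}.

\subsection{\textsf{Our results on Schubert coefficients.}}\label{sec:results}

Here is the precise form of Theorem \ref{thm:short}.

\begin{theorem}\label{thm:schubert}
Let $M$ be any matroid on $[n]$.
\begin{enumerate}[(a)]
\item Every Schubert coefficient $d_\lambda(M)$ is nonnegative.
\item Every equivariant Schubert coefficient $c_\lambda(M)$ lies in $\ZZ_{\ge0}[\alpha_1,\dots,\alpha_{n-1}]$.
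\end{enumerate}
\end{theorem}

\subsubsection{\textsf{Two examples.}}

Let $M=U_{2,4}$ and $\lambda=(2,2)$. Then $s_\lambda(M)=f(g_1)f(g_2)$, where $f(x)=(x-w_1)(x-w_2)$. This vanishes except on the four chambers where $3$ and $4$ are the heaviest elements. Adding their contributions gives
\[
c_{22}(U_{2,4})=\frac{f(w_3)-f(w_4)}{w_3-w_4}=\alpha_1+2\alpha_2+\alpha_3 .
\]

Now let $M$ be the non-Pappus matroid, which has rank $3$ on $9$ elements and is not realizable over any field. By the formulas of Klyachko \cite{Klyachko} and Hamre \cite{Hamre}, its Schubert coefficients are
\[
\begin{array}{c|cccccccc}
\lambda&62&53&44&611&521&431&422&332\\ \hline
d_\lambda(M)&15&15&6&13&24&15&6&3
\end{array}
\]
The coefficient $d_{44}$ shows how our proof works. Adjoin to $H^*(X_9)$ two classes $z_1,z_2$, each subject to $(z-g_1)(z-g_2)(z-g_3)=0$. The coefficient of $z_1^2z_2^2$ in
\[
(z_1-z_2)^2\cdot z_1^5z_2^5
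\]
is $-2s_{44}(g_1,g_2,g_3)$. Suppose that our ring behaves like the cohomology of a projective variety on which $z_1$ and $z_2$ are nef. Then $z_1^5z_2^5$ behaves like a surface, and on this surface $z_1-z_2$ is orthogonal to $z_1+z_2$ by symmetry. The Hodge index theorem gives $-2d_{44}\le0$.

For a general partition we replace $z_1-z_2$ by a product of Vandermonde determinants, and the Hodge index theorem by the Hodge--Riemann relations in high degree.

\subsection{\textsf{Our results on Schur classes.}}\label{sec:schurresults}

We prove much more than Theorem \ref{thm:schubert}. A \emph{generalized permutohedron} is a polytope $P\subset\RR^n$ whose edges are parallel to differences $\mathbf{e}_i-\mathbf{e}_j$ of standard basis vectors. Its support function $h_P(w)=\max_{x\in P}\langle x,w\rangle$ lies in $\cP$. Call $P$ \emph{positive} if it lies in the cone spanned by the vectors $\mathbf{e}_{k+1}-\mathbf{e}_k$. Every generalized permutohedron has a positive translate.

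\begin{theorem}\label{thm:main}
Let $M_1,\dots,M_s$ be matroids on $[n]$, let $\lambda^1,\dots,\lambda^s$ be partitions, and let $P_1,\dots,P_m$ be positive generalized permutohedra. Then
\[
\int s_{\lambda^1}(M_1)\cdots s_{\lambda^s}(M_s)\,h_{P_1}\cdots h_{P_m}\ \in\ \RR_{\ge0}[\alpha_1,\dots,\alpha_{n-1}].
\]
\end{theorem}

Setting the $\alpha_k$ to zero takes us to the ordinary cohomology ring $A(X_n)=\cP/(\alpha_1,\dots,\alpha_{n-1})$. There, products of Schur classes behave like classes of irreducible subvarieties in general position.

\begin{theorem}\label{thm:hodgeindex}
Let $S=s_{\lambda^1}(M_1)\cdots s_{\lambda^s}(M_s)\in A(X_n)$ have degree $n-1-m$, where $m\ge0$.
\begin{enumerate}[(a)]
\item The degree of $S$ on every torus orbit closure of dimension $n-1-m$ in $X_n$ is nonnegative. That is, $S$ is a tropical cycle with nonnegative weights.
\item If $m\ge2$ and $P_1,\dots,P_{m-2}$ are generalized permutohedra, the quadratic form
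\[
D\longmapsto\int S\,h_{P_1}\cdots h_{P_{m-2}}\,D^2
\]
on $A^1(X_n)$ has at most one positive eigenvalue.
\item For any generalized permutohedra $P_1,\dots,P_k$, the polynomial $\int S\,(x_1h_{P_1}+\cdots+x_kh_{P_k})^m$ is Lorentzian in the sense of \cite{BH}.
\end{enumerate}
\end{theorem}

\subsection{\textsf{Motivation and related results.}}\label{sec:related}

The class of an arbitrary matroid in the Grassmannian comes from the work of Speyer \cite{Speyer} and of Fink and Speyer \cite{FS}. Hamre proved Theorem \ref{thm:schubert}(a) for sparse paving matroids \cite{Hamre}. Hamre, Schr\"oter, Vecchi and Verkama related the coefficients to standard Young tableaux \cite{HSVV}. We know of no earlier proof for all matroids.

For nef vector bundles on projective varieties, Schur classes are nonnegative by Fulton and Lazarsfeld \cite{FL}, and satisfy the Hodge index theorem by Ross and Toma \cite{RT}. Berget, Eur, Spink and Tseng proved positivity and log-concavity for the \emph{Chern} classes of matroids, and raised the question of Schur classes \cite{BEST}. Chern classes correspond to partitions with a single row or column. That case already contains the $h$-vector, and so the bidegree of \cite{AB}. Every other Schur class is a determinant in Chern classes, and the difficulty is to control its signs.

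Several of our ingredients are borrowed. The tropical model of a matroid's projective bundle, supported on the product of a vector space and a Bergman fan, comes from \cite{BEST}, which builds on \cite{ADH}. The Hodge theory of combinatorial projective bundles is the subject of recent work of Larson and Partida \cite{LP}. The relation in Proposition \ref{prop:model} belongs to that circle of ideas, and we claim no novelty for it. Proposition \ref{prop:nef} is a small piece of the picture described by the decomposition theorem of Amini, Huh and Larson \cite{AHL}. We prove it directly, using a linear algebra version of the Schwarz lemma for period maps \cite{GS}.

The ring in Section \ref{sec:ring} is the abelianization, in the sense of Ellingsrud--Str\o mme \cite{ES} and Martin \cite{Martin}, of a flag bundle like the one used by Kempf and Laksov \cite{KL}. Extracting a coefficient by working over a product of projective spaces is the method of \cite{Graham,Anderson}. What we add is the observation that the Vandermonde class of the abelianization is primitive for reasons of symmetry, so that the Hodge--Riemann relations can replace transversality, together with Proposition \ref{prop:factors}, which makes this work equivariantly.

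\section{\textsf{Preliminaries from matroid theory.}}\label{sec:matroids}

\subsection{\textsf{Greedy bases and Bergman fans.}}

Let $M$ be a matroid of rank $r\ge1$ on $[n]$. Running the greedy algorithm in the order $\sigma(1),\dots,\sigma(n)$ produces a basis $B_\sigma$, which has maximum weight for every $w$ in the chamber of $\sigma$. On that chamber, $g_1,\dots,g_r$ are the coordinates $w_b$ with $b\in B_\sigma$. If $e\notin B_\sigma$, then $w_b\ge w_e$ for every $b$ in the unique circuit contained in $B_\sigma\cup e$.

Let $E$ be the set of non-loops of $M$. The support of the \emph{Bergman fan} of $M$ is the set $\Trop(M)$ of those $y\in\RR^E$ whose minimum on each circuit of $M|E$ is attained at least twice. We normalize by requiring $y_{\min E}=0$, so that $\Trop(M)$ has dimension $r-1$. A Euclidean space is the Bergman fan of a Boolean matroid.

\begin{lemma}\label{lem:greedy}
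If $w$ is in the chamber of $\sigma$ and $y\in\Trop(M)$, then $\max_{e\in E}(w_e-y_e)$ is attained at an element of $B_\sigma$.
\end{lemma}

\begin{proof}
Let $e\in E-B_\sigma$ and let $C$ be the circuit in $B_\sigma\cup e$. Some $b\in C-e$ has $y_b\le y_e$. Since $w_b\ge w_e$, we get $w_b-y_b\ge w_e-y_e$.
\end{proof}

\subsection{\textsf{The permutohedral variety.}}\label{sec:perm}

The ring $A(X_n)$ vanishes above degree $n-1$. In degree $n-1$ it is spanned by the point class
\[
\mathrm{pt}=(\max_e w_e)^{n-1},\qquad \int\mathrm{pt}=1 .
\]
Hence $\cP$ is generated as an $\RR[\alpha]$-module by $\mathrm{pt}$ and elements of smaller degree. The classes $h_P$ form the nef cone of $X_n$, and span $A^1(X_n)$. They do not change when $P$ is translated. The image of $s_\lambda(M)$ in $A(X_n)$ is the ordinary Schur polynomial $s_\lambda(g_1,\dots,g_r)$. For partitions that do not fit in the $r\times(n-r)$ rectangle, this Schur polynomial is zero in $A(X_n)$.

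The torus orbit closures in $X_n$ are indexed by ordered set partitions $(E_1,\dots,E_k)$ of $[n]$. Each is a product of $k$ smaller permutohedral varieties. The total Chern class $\prod_i(1+g_i)$ restricts on it to the product of the total Chern classes of the minors $M|(E_1\cup\cdots\cup E_j)/(E_1\cup\cdots\cup E_{j-1})$; see \cite[Section 5]{BEST}.

\section{\textsf{Preliminaries from Hodge theory.}}\label{sec:hodge}

\subsection{\textsf{Lefschetz algebras.}}

\begin{definition}
A \emph{Lefschetz algebra of degree $d$} is a nonzero finite-dimensional commutative graded $\RR$-algebra $A=A^0\oplus\cdots\oplus A^d$, with a linear map $\deg:A^d\to\RR$ and a nonempty open convex cone $K\subseteq A^1$, such that the following hold for all $\ell\in K$ and $i\le d/2$.
\begin{enumerate}[(1)]
\item The pairing $A^i\times A^{d-i}\to\RR$ given by $\deg(ab)$ is perfect.
\item Multiplication by $\ell^{d-2i}$ is a bijection $A^i\to A^{d-i}$.
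\item If $\eta\in A^i$ is nonzero and \emph{primitive}, meaning that $\ell^{d-2i+1}\eta=0$, then $(-1)^i\deg(\ell^{d-2i}\eta^2)>0$.
\end{enumerate}
The elements of the closure of $K$ are called \emph{nef}.
\end{definition}

The next result is the descent lemma of Cattani, Kaplan and Schmid \cite{CKS}. See \cite[Section 3]{Cattani} for a formulation in the language of Lefschetz modules.

\begin{theorem}\label{thm:descent}
Let $A$ be a Lefschetz algebra of degree $d$, and let $h\ne0$ be nef. Then $A/\ann(h)$, with the degree map $a\mapsto\deg(ha)$ and the image of $K$, is a Lefschetz algebra of degree $d-1$.
\end{theorem}

By iteration, if $\Xi\neq0$ is a product of $k$ nef classes, then $A/\ann(\Xi)$ is a Lefschetz algebra of degree $d-k$. Nef classes of $A$ remain nef in it.

\subsection{\textsf{Chow rings of fans.}}

Let $\Sigma$ be a unimodular fan in $\RR^k$. Its \emph{Chow ring} $A(\Sigma)$ is the ring of continuous functions on the support of $\Sigma$ that are polynomial on each cone, modulo the ideal generated by the linear functions on $\RR^k$. For a ray $\rho$, identified with its primitive vector, let $t_\rho$ be the piecewise linear function that is $1$ at $\rho$ and $0$ on the other rays. It vanishes outside the cones containing $\rho$. Every function $\varphi$ that is linear on the cones of $\Sigma$ equals $\sum_\rho\varphi(\rho)t_\rho$.

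\begin{theorem}\cite{AHK,ADH}\label{thm:fans}
Let $V\subseteq\RR^k$ be a product of supports of Bergman fans, and let finitely many rational piecewise linear functions on $\RR^k$ be given. There is a unimodular fan $\Sigma$ with support $V$ such that:
\begin{enumerate}[(1)]
\item on each cone, the given functions are linear and totally ordered;
\item $A(\Sigma)$ is a Lefschetz algebra of degree $\dim V$;
\item every convex piecewise linear function on $\RR^k$ that is linear on the cones of $\Sigma$ is nef.
\end{enumerate}
\end{theorem}

Indeed, take a projective unimodular refinement of a sufficiently large rational hyperplane arrangement, and let $\Sigma$ be its subfan with support $V$. Bergman fans are Lefschetz with respect to the cone of strictly convex functions \cite{AHK}, and so are their products \cite[Section 5]{ADH}. Among simplicial fans with a strictly convex function, this property depends only on the support \cite[Theorem 1.6]{ADH}.

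The degree map gives weight one to every maximal cone. The degree of a product of piecewise linear functions is computed by taking successive corner loci, and does not depend on $\Sigma$ \cite{AR}. Consequently, if $V=V'\times V''$, if $\varphi$ is a product of $\dim V'$ piecewise linear functions on $V'$, and if $\psi$ is a product of $\dim V''$ piecewise linear functions on $V$, then
\begin{equation}\label{eq:slice}
\deg_V(\varphi\psi)=\deg_{V'}(\varphi)\cdot\deg_{V''}\big(\psi|_{\{0\}\times V''}\big).
\end{equation}
We also need the normalizations \cite[Section 5]{AHK}
\begin{equation}\label{eq:one}
\deg_{\Trop(M)}\big(\max_e(-y_e)\big)^{r-1}=1,\qquad \deg_{\RR^k}\max(0,u_1,\dots,u_k)^k=1 .
\end{equation}

\section{\textsf{A Hodge--Riemann inequality for nef classes.}}\label{sec:nef}

In degrees above one, the Hodge--Riemann relations do not simply pass to the boundary of $K$, because the space of primitive classes can jump. We show that they do pass to the boundary for polynomials in the nef classes involved.

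\begin{proposition}\label{prop:nef}
Let $A$ be a Lefschetz algebra of degree $2p$ and let $h_1,\dots,h_k$ be nef. If $\eta\in A^p$ is a polynomial in $h_1,\dots,h_k$ and $(h_1+\cdots+h_k)\,\eta=0$, then
\[
(-1)^p\deg(\eta^2)\ge0 .
\]
\end{proposition}

We first recall the Hodge metric. Let $A$ be a Lefschetz algebra of degree $d\ge1$ and let $\ell\in K$. Write $\sL$ for multiplication by $\ell$, and let $\sH$ act on $A^i$ by $2i-d$. There is a unique operator $\Lambda$ of degree $-1$ with $[\sL,\Lambda]=\sH$, and these three operators span a copy of $\mathfrak{sl}_2$. The Weyl element $\sW=e^{\sL}e^{-\Lambda}e^{\sL}$ conjugates $\sL,\Lambda,\sH$ to $-\Lambda,-\sL,-\sH$. For a primitive $\xi\in A^i$ and $m=d-2i$, it acts by
\[
\sW\Big(\frac{\ell^j\xi}{j!}\Big)=(-1)^j\frac{\ell^{m-j}\xi}{(m-j)!}.
\]
Declare the $A^i$ to be orthogonal, and put $\langle a,b\rangle_\ell=(-1)^i\deg(a\cdot\sW b)$ for $a,b\in A^i$. By the Hodge--Riemann relations this is a positive definite inner product, for which the Lefschetz decomposition is orthogonal. The adjoint of multiplication by $h\in A^1$ is $h^*=-\sW^{-1}h\sW$. In particular $\sL^*=\Lambda$.

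\begin{lemma}\label{lem:schwarz}
There is a constant $C$, depending only on $A$, with the following property. If $h\in A^1$ and $\ell+th\in K$ for all $|t|<1$, then $\|ha\|_\ell\le C\|a\|_\ell$ for all $a\in A$.
\end{lemma}

\begin{proof}
Let $\sL,\Lambda,\sW$ and the inner product be those attached to $\ell+th$. They depend smoothly on $t$, and we write a prime for $d/dt$.

The operator $h$ commutes with $\sL$ and has weight $2$. So there is a map of $\mathfrak{sl}_2$-modules $\phi:\mathfrak{sl}_2\to\operatorname{End}(A)$, for the adjoint actions, with $\phi(\sL)=h$. Conjugating by $\sW$ gives $\phi(\Lambda)=h^*$. Put $\sX=\frac12\phi(\sH)=\frac12[h,\Lambda]$. Then
\[
[\sX,\sL]=h,\qquad[\sX,\Lambda]=-h^*,\qquad\sX\sW=-\sW\sX .
\]
Differentiating $[\sL,\Lambda]=\sH$ gives $[\sL,\Lambda'+h^*]=0$. An operator of negative weight that commutes with $\sL$ is zero, so $\Lambda'=-h^*$. Thus $\sL'=[\sX,\sL]$ and $\Lambda'=[\sX,\Lambda]$. Since $\sW$ is a polynomial in $\sL$ and $\Lambda$, we get $\sW'=[\sX,\sW]=-2\sW\sX$. Therefore
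\begin{equation}\label{eq:metric}
\langle a,a\rangle'=-2\langle a,\sX a\rangle .
\end{equation}

Let $\nu(t)=\tr(h^*h)^{1/2}$ and $\kappa=\tr(\Lambda\sL)^{1/2}$ be the Hilbert--Schmidt norms of $h$ and $\sL$. The number $\kappa>0$ depends only on the dimensions of the $A^i$. The function $u(t)=\tr(\Lambda h)$ satisfies $|u|\le\kappa\nu$ by Cauchy--Schwarz, so
\[
u'=-\nu^2\le-u^2/\kappa^2\qquad\text{on }(-1,1).
\]
If $u(-\frac12)>0$, then $u>0$ and $(1/u)'\ge\kappa^{-2}$ on $(-1,-\frac12]$. It follows that $u(-\frac12)\le2\kappa^2$ in all cases. In the same way $u(\frac12)\ge-2\kappa^2$. Hence
\[
\int_{-1/2}^{1/2}\nu^2\,dt\le4\kappa^2,\qquad\text{and so}\qquad\int_{-1/2}^{1/2}\nu\,dt\le2\kappa .
\]
In particular $\nu(t_0)\le2\kappa$ for some $t_0$ with $|t_0|\le\frac12$. The operator norm of $\sX$ is at most $\kappa\nu$. By \eqref{eq:metric}, the norms of any vector at times $0$ and $t_0$ differ by a factor of at most $e^{2\kappa^2}$. So $C=2\kappa e^{4\kappa^2}$ works.
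\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nef}]
The case $p=0$ is part of the definition, so let $d=2p\ge2$. Put $\ell=h_1+\cdots+h_k$, fix $\omega\in K$, and let $\|\cdot\|_\epsilon$ be the norm attached to $\ell_\epsilon=\ell+\epsilon\omega\in K$, where $\epsilon>0$. By Lemma \ref{lem:schwarz}, multiplication by any of $h_1,\dots,h_k,\epsilon\omega$ has operator norm at most $C$. Since $\eta$ is a fixed polynomial in the $h_i$ and $\ell\eta=0$,
\[
\|\ell_\epsilon\eta\|_\epsilon=\|\eta\cdot\epsilon\omega\|_\epsilon\le C'\|\epsilon\omega\|_\epsilon
\]
with $C'$ independent of $\epsilon$.

We claim that $\|\epsilon\omega\|_\epsilon\to0$ as $\epsilon\to0$. If $\deg(\ell^d)=0$, then
\[
\|\epsilon\omega\|^2_\epsilon\le C^2\|1\|^2_\epsilon=C^2\deg(\ell_\epsilon^d)/d!\longrightarrow0 .
\]
Otherwise $c_\epsilon=\deg(\omega\ell_\epsilon^{d-1})/\deg(\ell_\epsilon^d)$ stays bounded. The class $\omega-c_\epsilon\ell_\epsilon$ is primitive, so
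\[
\|\omega\|_\epsilon^2=\frac{c_\epsilon^2\deg(\ell_\epsilon^d)}{(d-1)!}-\frac{\deg\big((\omega-c_\epsilon\ell_\epsilon)^2\ell_\epsilon^{d-2}\big)}{(d-2)!}
\]
stays bounded as well. This proves the claim.

Write $\eta=\eta_\epsilon+\xi_\epsilon$, with $\ell_\epsilon\eta_\epsilon=0$ and $\xi_\epsilon\in\ell_\epsilon A^{p-1}$. The eigenvalues of $\Lambda\sL=\sL^*\sL$ on $\ell_\epsilon A^{p-1}$ are positive integers. Hence
\[
\|\xi_\epsilon\|_\epsilon\le\|\ell_\epsilon\xi_\epsilon\|_\epsilon=\|\ell_\epsilon\eta\|_\epsilon\longrightarrow0 .
\]
In the middle degree, $\sW$ acts by $\pm1$ on each Lefschetz summand, and by $+1$ on the primitive one. Therefore $(-1)^p\deg(\eta^2)\ge\|\eta_\epsilon\|_\epsilon^2-\|\xi_\epsilon\|_\epsilon^2$. Now let $\epsilon\to0$.
\end{proof}

\section{\textsf{The tower of a matroid.}}\label{sec:tower}

Fix pairs $(M_1,\lambda^1),\dots,(M_s,\lambda^s)$, and let $S\in\cP$ be the product of their Schur classes. Fix also $J=(J_1,\dots,J_{n-1})\in\ZZ_{\ge0}^{n-1}$. We write $|J|$ for the sum of its entries, and $[\alpha^J]$ for the coefficient of $\alpha_1^{J_1}\cdots\alpha_{n-1}^{J_{n-1}}$.

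Every construction below is made once for each pair, with its own variables. We describe it for a typical pair $(M,\lambda)$, where $M$ has rank $r$ and set of non-loops $E$. We assume that
\begin{equation}\label{eq:assume}
r\ge1\qquad\text{and}\qquad m_1<\max E .
\end{equation}
This costs nothing. If $r=0$ then $s_\lambda(M)=1$. If $m_1\ge\max E$, then the first column of the defining determinant vanishes on every chamber, and $s_\lambda(M)=0$.

\subsection{\textsf{The ring.}}\label{sec:ring}

Let $R_0=\cP/(\alpha_1^{J_1+1},\dots,\alpha_{n-1}^{J_{n-1}+1})$. Form the ring $R$ by adjoining to $R_0$, for each pair, a triangular array of variables $z_{j,i}$ of degree one, where $1\le i\le j\le r$, subject to
\begin{equation}\label{eq:relations}
\prod_{k=1}^{r}(z_{r,i}-g_k)=0,\qquad\qquad\prod_{k=1}^{j+1}(z_{j,i}-z_{j+1,k})=0\quad(j<r).
\end{equation}
We call $j$ the \emph{level} of $z_{j,i}$. Its relation is monic of degree $\delta_j$, where $\delta_r=r$ and $\delta_j=j+1$ for $j<r$. So $R$ is a free $R_0$-module, with a basis consisting of the monomials in which each $z_{j,i}$ has exponent less than $\delta_j$. Let $z^{\mathrm{top}}$ be the largest of these monomials, and let $\pi_*:R\to R_0$ extract its coefficient.

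Put $m_{r+1}=0$ and define
\[
q_j(x)=\prod_{m_{j+1}<l\le m_j}(x-w_l),\qquad\Omega_j=\prod_{i=1}^jq_j(z_{j,i}),\qquad\Delta_j=\prod_{1\le i<k\le j}(z_{j,i}-z_{j,k}).
\]
Let $\Omega$ and $\Delta$ be the products of all the $\Omega_j$ and of all the $\Delta_j$, over all levels of all pairs. Let $G$ be the corresponding product of symmetric groups, which acts on $R$ by permuting the variables within each level. The element $\Omega$ is invariant, and $\Delta$ is \emph{antisymmetric}: every transposition changes its sign.

Write $|f|$ for the degree of a homogeneous element $f$, and put
\[
p=|\Delta|,\qquad d=|J|+n-1+|z^{\mathrm{top}}| .
\]
One pair contributes $\sum_jm_j=|\lambda|+\binom r2$ to $|\Omega|$, and $\sum_jj(\delta_j-1)-\sum_jj(j-1)=\binom r2$ to $|z^{\mathrm{top}}|-2p$. Hence
\begin{equation}\label{eq:count}
d-|\Omega|-2p=|J|+n-1-|S| .
\end{equation}

\begin{lemma}\label{lem:ring}
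\begin{enumerate}[(a)]
\item The degree $d$ part of $R$ is spanned by $\alpha^J\cdot\mathrm{pt}\cdot z^{\mathrm{top}}$.
\item The antisymmetric part of $R$ is zero in degrees greater than $d-p$, and has dimension at most one in degree $d-p$.
\item $\pi_*(\Delta^2\Omega)=(-1)^p\,\#G\cdot S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Section \ref{sec:perm}, $R_0$ vanishes above degree $|J|+n-1$, and is spanned in that degree by $\alpha^J\cdot\mathrm{pt}$.

\medskip\noindent
(b) The group $G$ permutes the monomial basis. A monomial with two equal exponents on one level is fixed by a transposition, so it does not occur in an antisymmetric element. The remaining monomials have degree at most $|z^{\mathrm{top}}|-p$, with equality for a single $G$-orbit. Combine this with the description of $R_0$ just given.

\medskip\noindent
(c) It is enough to treat one pair. We compute $\pi_*$ one level at a time, starting with level $1$. For indeterminates $x_1,\dots,x_\delta$, the coefficient of $z^{\delta-1}$ in the remainder of a polynomial $\varphi(z)$ modulo $\prod_k(z-x_k)$ is
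\[
\sum_i\frac{\varphi(x_i)}{\prod_{k\ne i}(x_i-x_k)} .
\]
Apply this in each of the $j$ variables of level $j$ to $\Delta_j^2F$, where $F$ is symmetric in those variables. The terms with a repeated index vanish, and we obtain $(-1)^{\binom j2}j!\,\partial F$, where
\[
\partial F=\sum_{I\subseteq[\delta],\ |I|=j}\ \frac{F(x_I)}{\prod_{i\in I,\,k\notin I}(x_i-x_k)} .
\]
For polynomials $\varphi_1,\dots,\varphi_j$ in one variable, write $[\varphi_1,\dots,\varphi_j]$ for the symmetric polynomial $\det(\varphi_a(x_i))/\prod_{i<k}(x_i-x_k)$ in $j$ variables. If $\delta=j+1$, Laplace expansion gives
\[
\partial[\varphi_1,\dots,\varphi_j]=[\varphi_1,\dots,\varphi_j,1].
\]
Multiplying by $\Omega_{j+1}$ then multiplies every entry of the bracket by $q_{j+1}$. Starting from $\Omega_1=[q_1]$, we arrive at level $r$ with
\[
[\,q_1q_2\cdots q_r,\ q_2\cdots q_r,\ \dots,\ q_r\,]=s_\lambda(z_{r,1},\dots,z_{r,r}\,|\,w),
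\]
because $q_j\cdots q_r=(x-w_1)\cdots(x-w_{m_j})$. At level $r$ we have $\delta=j$, and $\partial$ substitutes $g_i$ for $z_{r,i}$.
\end{proof}

\subsection{\textsf{The fan.}}\label{sec:fan}

We now realize the variables $z_{j,i}$ as convex functions. Put $J_0=(|J|+1)\binom n2$. Let $V$ be the product space with coordinates
\[
a\in\RR^{n-1},\qquad u_k\in\RR^{J_k}\quad(0\le k<n),
\]
and, for each pair,
\[
y_1,\dots,y_r\in\Trop(M),\qquad c_{j,i}=(c_{j,i,1},\dots,c_{j,i,j+1})\in\{0\}\times\RR^{j}\quad(1\le i\le j<r).
\]
Its dimension is $J_0+d$.

On the ambient Euclidean space, let $\theta_k$ be the maximum of $0$ and the coordinates of $u_k$. Define a piecewise linear map $w$ from this space to $N$ by
\[
\alpha_k=a_k+\theta_0+\theta_k\qquad(1\le k<n).
\]
Through this map we regard the elements of $\cP$ as functions on the ambient space. For $1\le l\le\max E$, define
\begin{equation}\label{eq:z}
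z^l_{r,i}=\max_{e\in E,\ e\ge l}(w_e-y_{i,e}),\qquad z^l_{j,i}=\max_{1\le k\le j+1}\big(z^l_{j+1,k}+c_{j,i,k}\big)\quad(j<r).
\end{equation}
Here $l$ is an index, not an exponent. We put $z_{j,i}=z^1_{j,i}$, so that $z_{j,i}\ge z^l_{j,i}$ for all $l$.

Apply Theorem \ref{thm:fans} to the functions $\theta_k$ and $w_e$ and to all the terms of the maxima in \eqref{eq:z}. We obtain a fan $\Sigma$ and a Lefschetz algebra $A=A(\Sigma)$ of degree $J_0+d$. Each cone of $\Sigma$ maps linearly into a chamber, so we have a ring map $\cP\to A$.

\begin{lemma}\label{lem:convex}
The following classes are nef in $A$: the class $\theta_0$, the classes $z^l_{j,i}-w_l$, the classes $z_{j,i}$, and $h_P$ for every positive generalized permutohedron $P$.
\end{lemma}

\begin{proof}
The functions $\theta_k$ and $\alpha_k$ are convex, and hence so is $w_e-w_l$ for $e\ge l$. Sums and maxima of convex functions are convex, so $z^l_{j,i}-w_l$ is convex. Taking $l=1$ gives $z_{j,i}$, because $w_1=0$. Finally, $h_P$ is a maximum of nonnegative combinations of the $\alpha_k$.
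\end{proof}

The coordinates $u_0$ were introduced only to make the next proof work. Put $\Theta=\theta_0^{J_0}$.

\begin{proposition}\label{prop:model}
The functions above define a ring map $R\to A/\ann(\Theta)$. For every $f\in R$ of degree $d$,
\[
\deg(\Theta f)=[\alpha^J]\int\pi_*f .
\]
\end{proposition}

\begin{proof}
The function $\theta_k\prod_i(\theta_k-u_{k,i})$ is identically zero, so $\theta_k^{J_k+1}=0$ in $A$ for $0\le k<n$. Modulo $\ann(\Theta)$ we therefore have $\theta_0=0$ and $\alpha_k=\theta_k$, and so $\alpha_k^{J_k+1}=0$. Likewise $\prod_k(z_{j,i}-z_{j+1,k}-c_{j,i,k})$ is identically zero, which gives the second relation in \eqref{eq:relations}.

For the first relation, let $\Phi=\prod_{e<e'}(w_{e'}-w_e)$, a product over all pairs in $[n]$. Let $\Phi_\sigma$ equal $\Phi$ on the chamber of $\sigma$ and zero elsewhere. Then $\Phi_\sigma\in\cP$, since $\Phi$ vanishes on all walls. By Lemma \ref{lem:greedy},
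\[
\Phi_\sigma\prod_{b\in B_\sigma}(z_{r,i}-w_b+y_{i,b})=0
\]
as a function on $V$. The $y_{i,b}$ are linear, so $\Phi_\sigma\prod_k(z_{r,i}-g_k)=0$ in $A$. Summing over $\sigma$ gives $\Phi\prod_k(z_{r,i}-g_k)=0$.

It remains to see that $\Phi$ divides $\Theta$ in $A$. We have $w_{e'}-w_e=(e'-e)\theta_0+\vartheta$, where $\vartheta=\theta_e+\cdots+\theta_{e'-1}$ satisfies $\vartheta^{|J|+1}=0$. Hence $w_{e'}-w_e$ divides $\theta_0^{|J|+1}$. Multiplying over the $\binom n2$ pairs shows that $\Phi$ divides $\Theta$, and the ring map is well defined.

By Lemma \ref{lem:ring}(a), it suffices to check the formula for $f=\alpha^J\cdot\mathrm{pt}\cdot z^{\mathrm{top}}$. The right side is $1$, and the left side is
\[
\deg\Big(\prod_{k=0}^{n-1}\theta_k^{J_k}\cdot(\max_ew_e)^{n-1}\cdot z^{\mathrm{top}}\Big).
\]
Apply \eqref{eq:slice} to set to zero, in turn, the $u_k$, then $a$, then the $y_i$, and then the $c_{j,i}$ for $j=r-1,\dots,1$. At each step the factor that splits off is one of those in \eqref{eq:one}. So the left side is $1$ too.
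\end{proof}

\subsection{\textsf{Nef factors.}}\label{sec:factors}

When $J=0$, all the $w_l$ vanish in $A/\ann(\Theta)$, and $\Theta\Omega$ is a product of nef classes. For general $J$, the factors $z_{j,i}-w_l$ of $\Omega$ need not be nef. Let $\Omega'\in A$ be obtained from $\Omega$ by replacing each factor $z_{j,i}-w_l$ with the nef class $z^l_{j,i}-w_l$. These classes are defined because of \eqref{eq:assume}. The Vandermonde class does not notice the replacement.

\begin{proposition}\label{prop:factors}
We have $\Delta\Omega=\Delta\Omega'$ in $A$.
\end{proposition}

\begin{proof}
We use the following fact about a polynomial $q$ and elements $x,x_1,\dots,x_k$ of a commutative ring:
\begin{equation}\label{eq:lagrange}
q(x)\prod_{a<b}(x_a-x_b)\ \in\ \Big(\prod_a(x-x_a),\ q(x_1),\dots,q(x_k)\Big).
\end{equation}
To see it, divide $q$ by the monic polynomial with roots $x_a$, and express the remainder through its values $q(x_a)$ using Cramer's rule.

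It is enough to treat one pair. Put $\Gamma_j=\prod_{j'>j}\Delta_{j'}\Omega_{j'}$.

\medskip\noindent
\emph{Claim.} Let $m_{j+1}<l\le m_1$, and let $\rho$ be a ray of $\Sigma$ with $z_{j,i}(\rho)>z^l_{j,i}(\rho)$. Then
\[
t_\rho\,\Gamma_j\prod_{m_{j+1}<e<l}(z_{j,i}-w_e)=0\quad\text{in }A.
\]

We prove the claim by downward induction on $j$. First let $j=r$. On each cone containing $\rho$, the function $z_{r,i}$ equals one of its terms $w_e-y_{i,e}$. This term attains the maximum at $\rho$, so $e<l$. Therefore $t_\rho\prod_{e\in E,\,e<l}(z_{r,i}-w_e+y_{i,e})$ is identically zero, and the claim follows.

Now let $j<r$, and put $q(x)=\prod_{m_{j+1}<e<l}(x-w_e)$. Let $I$ be the set of $k$ such that $z_{j,i}=z_{j+1,k}+c_{j,i,k}$ at $\rho$. As before,
\begin{equation}\label{eq:first}
t_\rho\prod_{k\in I}(z_{j,i}-z_{j+1,k})=0\quad\text{in }A.
\end{equation}
For $k\in I$, the inequalities
\[
z_{j+1,k}+c_{j,i,k}=z_{j,i}>z^l_{j,i}\ge z^l_{j+1,k}+c_{j,i,k}
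\]
hold at $\rho$. So the inductive hypothesis applies to $z_{j+1,k}$, and gives
\begin{equation}\label{eq:second}
t_\rho\,\Gamma_{j+1}\,q_{j+1}(z_{j+1,k})\,q(z_{j+1,k})=0 .
\end{equation}
By \eqref{eq:first} and \eqref{eq:second}, the element $t_\rho\Gamma_{j+1}\Omega_{j+1}$ annihilates the ideal in \eqref{eq:lagrange}, where $x=z_{j,i}$ and the $x_a$ are the $z_{j+1,k}$ with $k\in I$. Their Vandermonde product divides $\Delta_{j+1}$. Hence $t_\rho\Gamma_j\,q(z_{j,i})=0$, which proves the claim.

\medskip
The difference $z_{j,i}-z^l_{j,i}$ is a linear combination of the $t_\rho$ that appear in the claim. Consequently
\begin{equation}\label{eq:replace}
\big(z_{j,i}-z^l_{j,i}\big)\,\Gamma_j\prod_{m_{j+1}<e<l}(z_{j,i}-w_e)=0 .
\end{equation}
Replace the factors of $\Omega$ one at a time, in increasing order of $j$, and for fixed $j$ in decreasing order of $l$. When $z_{j,i}-w_l$ is replaced, the product of the other factors of $\Delta\Omega$ is still divisible by $\Gamma_j\prod_{m_{j+1}<e<l}(z_{j,i}-w_e)$. By \eqref{eq:replace}, the total product does not change.
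\end{proof}

\section{\textsf{Proofs of the main theorems.}}\label{sec:proofs}

We keep the notation of Section \ref{sec:tower}. For a product $\Psi$ of support functions of positive generalized permutohedra, put
\[
\Xi=\Theta\,\Omega'\,\Psi\in A .
\]
By Lemma \ref{lem:convex}, this is a product of nef classes. If $\Xi\ne0$, then Theorem \ref{thm:descent} and \eqref{eq:count} show that $A/\ann(\Xi)$ is a Lefschetz algebra of degree
\begin{equation}\label{eq:degree}
d-|\Omega|-|\Psi|=2p+|J|+n-1-|S|-|\Psi| .
\end{equation}
Proposition \ref{prop:factors} gives
\begin{equation}\label{eq:xi}
\Xi\,\Delta=\Theta\cdot\Delta\,\Omega\,\Psi .
\end{equation}
Together with Proposition \ref{prop:model} and Lemma \ref{lem:ring}(c), this yields the formula on which both proofs rest. For every $f\in\cP$ of degree $|J|+n-1-|S|-|\Psi|$,
\begin{equation}\label{eq:master}
[\alpha^J]\int S\,\Psi f=\frac{(-1)^p}{\#G}\,\deg\big(\Xi\,\Delta^2f\big).
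\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Psi=h_{P_1}\cdots h_{P_m}$. The polynomial $\int S\Psi$ is homogeneous of degree $|S|+|\Psi|-(n-1)$. Fix a monomial $\alpha^J$ of this degree. If $\Xi=0$, its coefficient is zero by \eqref{eq:master}. Otherwise $A/\ann(\Xi)$ is a Lefschetz algebra of degree $2p$, by \eqref{eq:degree}.

Let $\ell$ be the sum of all the $z_{j,i}$. The element $\ell\Delta\Omega\Psi$ of $R$ is antisymmetric, and its degree is $1+p+(d-2p)>d-p$. It is therefore zero, by Lemma \ref{lem:ring}(b). By \eqref{eq:xi} and Proposition \ref{prop:model}, we have $\ell\Delta=0$ in $A/\ann(\Xi)$.

The class $\Delta$ is a polynomial of degree $p$ in the nef classes $z_{j,i}$, whose sum is $\ell$. Proposition \ref{prop:nef} gives $(-1)^p\deg(\Xi\Delta^2)\ge0$. By \eqref{eq:master} with $f=1$, the coefficient of $\alpha^J$ in $\int S\Psi$ is nonnegative.
\end{proof}

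\begin{proof}[Proof of Theorems \ref{thm:short} and \ref{thm:schubert}]
The function $\max(0,w_e)$ is the support function of the segment from $0$ to $\mathbf{e}_e-\mathbf{e}_1$, which is a positive generalized permutohedron. So Theorem \ref{thm:main} applies to the integral in Definition \ref{def:c}. This proves part (b) of Theorem \ref{thm:schubert}, and part (a) is the case $|\lambda|=n-c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hodgeindex}(a)]
By Section \ref{sec:perm} and the Littlewood--Richardson rule, the restriction of $S$ to an orbit closure is a nonnegative combination of external products, each factor of which is a product of Schur classes of minors on a smaller permutohedral variety. Their degrees are nonnegative by Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of (b)]
Take $J=0$, so that $R_0=A(X_n)$. Translate the $P_i$ to make them positive, and let $\Psi=h_{P_1}\cdots h_{P_{m-2}}$. If $\Xi=0$, the quadratic form is zero by \eqref{eq:master}. Otherwise $A/\ann(\Xi)$ is a Lefschetz algebra of degree $2p+2$.

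Choose positive generalized permutohedra $Q_1,\dots,Q_k$ whose classes span $A^1(X_n)$, and let $\ell$ be the sum of all the $z_{j,i}$ and all the $h_{Q_i}$. For $D\in A^1(X_n)$, the element $\ell\Delta D\,\Omega\Psi$ of $R$ is antisymmetric of degree $d-p$. By Lemma \ref{lem:ring}(b), it vanishes for all $D$ in a subspace $U\subseteq A^1(X_n)$ of codimension at most one.

Let $D\in U$. By \eqref{eq:xi}, the class $\Delta D$ is annihilated by $\ell$ in $A/\ann(\Xi)$. It is a polynomial of degree $p+1$ in the nef classes whose sum is $\ell$. Proposition \ref{prop:nef} gives $(-1)^{p+1}\deg(\Xi\Delta^2D^2)\ge0$, so $\int S\Psi D^2\le0$ by \eqref{eq:master}. A form that is negative semidefinite on $U$ has at most one positive eigenvalue.
\end{proof}

\begin{proof}[Proof of (c)]
Lorentzian polynomials form a closed set, so we may assume that the $h_{P_i}$ lie in the interior of the nef cone. By Theorem \ref{thm:main}, the multilinear form $\int S\,D_1\cdots D_m$ is nonnegative on nef classes. Hence it is either identically zero or positive on the interior of the nef cone. In the first case our polynomial is zero. In the second, all its coefficients are positive, and by (b) each partial derivative of order $m-2$ is a quadratic form with at most one positive eigenvalue. Such a polynomial is Lorentzian \cite[Theorem 2.25]{BH}.
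\end{proof}

\section{\textsf{Future directions.}}

\begin{itemize}
\item Berget and Fink \cite{BF22} also conjecture that the Schubert coefficients of the class of a matroid in $K$-theory alternate in sign. Theorem \ref{thm:schubert} proves only the leading order part of that conjecture. Can the tower of Section \ref{sec:tower} be combined with a vanishing theorem to prove the rest?
\item The bidegree in \cite{AB} counts bases by their activities. What does $d_\lambda(M)$ count? Our proof gives no combinatorial rule.
\item A flag matroid has a class in a partial flag variety. Are its Schubert coefficients nonnegative? Theorem \ref{thm:main} shows that it pairs nonnegatively with every product of Schubert classes pulled back from Grassmannians.
\end{itemize}

\end{document}
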